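\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{leftmargin=*}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oD}{\overline{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dv}{\,d\mathrm{vol}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
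\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Complete Calabi-Yau metrics on the complement of an arbitrary fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the complement of one fibre in a compact K\"ahler manifold fibred over $\P^1$, and suppose that $M$ has a holomorphic volume form $\Omega$ which is meromorphic at infinity. We prove that $M$ admits a complete Ricci-flat K\"ahler metric if and only if $\Omega$ is not square-integrable. The deleted fibre may have arbitrary singularities. There is then exactly one complete solution of the Calabi-Yau equation in the $\ddb$-class of each K\"ahler form on the compactification, with no condition imposed at infinity, and we compute its volume growth. Every complete Ricci-flat K\"ahler metric of linear volume growth on $M$ converges exponentially in the Gromov-Hausdorff sense to a cylinder with compact, possibly singular, cross-section. Finally, we show that the Haskins-Hein-Nordstr\"om compactifications of asymptotically cylindrical Calabi-Yau manifolds always fibre over $\P^1$, answering a question of theirs.
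\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Background and overview}
Suppose that a projective manifold is fibred over $\P^1$ by anticanonical divisors. Tian and Yau \cite[Cor 5.1]{TY} showed that the complement of a \emph{smooth} fibre carries a complete Ricci-flat K\"ahler metric. Haskins, Hein and Nordstr\"om \cite[Thm D]{HHN} extended this to anticanonical suborbifolds with torsion normal bundle and proved that the metrics are asymptotically cylindrical (ACyl) at an exponential rate. They also proved that every simply-connected irreducible ACyl Calabi-Yau manifold of dimension $n>2$ arises in this way \cite[Thm C]{HHN}, and that the metric is unique in its class once its asymptotics are fixed \cite[Thm E]{HHN}. Chen and Wei \cite{CW} have since treated smooth divisors with any numerically trivial normal bundle.

\emph{Singular} fibres have been removed in special cases: by Hein \cite{Hein} for rational elliptic surfaces, by Wang \cite{Wang} for isotrivial fibrations, and by Liang and Zhang \cite{LZ} for certain abelian fibred threefolds. The closest result to ours is due to Liang \cite{Liang}. It concerns $K3$ fibred threefolds with at most one node on each fibre, and gives a complete metric on the complement of a nodal fibre when the fibres are sufficiently small compared with the base. These constructions start from an approximate solution at infinity, so they require a detailed description of the degenerating Ricci-flat metrics on the fibres. No such description is available in general.

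This paper has three aims:
\begin{enumerate}
\item To prove existence and uniqueness on the complement of an arbitrary fibre, in every dimension and with no smallness assumption.
\item To answer, for these manifolds, the questions about linear volume growth raised in the concluding remarks of \cite{HHN}.
\item To show that the manifolds of \cite[Thms C and D]{HHN} all belong to this class.
\end{enumerate}

We do not use an approximate solution. Because the base is a curve, the fibrewise Monge-Amp\`ere energy of a solution satisfies a \emph{linear} equation with known right-hand side. Together with a rough Skoda inequality on the degenerating fibres, this determines the potential up to an error $O(\log|z|)$, where $z$ is the coordinate on the base. The base contributes a term that is at least as convex as $(\log|z|)^2$, and this margin is enough for the Schwarz lemma to give completeness.

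\subsection*{Basic terminology}

\begin{definition}\label{d:model}
A \emph{fibred model} $(\oM,f,\Omega)$ consists of a compact connected K\"ahler manifold $\oM$ of complex dimension $n\geq2$, a surjective holomorphic map $f:\oM\to\P^1$ with connected fibres, and a meromorphic $n$-form $\Omega$ on $\oM$ with neither zeros nor poles on $M=\oM\setminus F$, where $F=f^{*}(\infty)$.
\end{definition}

We write $f=z=e^{t+i\theta}$ on $M$, $F_z=f^{-1}(z)$ and $\mu=i^{n^2}\Omega\wedge\bar\Omega$. Functions and forms on $\C$ are identified with their pullbacks. We write $A\sim B$ if $C^{-1}B\leq A\leq CB$, and $B_r$ denotes a geodesic ball about a fixed point.

Blowing up inside $F$ changes neither $M$ nor $\Omega$, and a K\"ahler form on $\oM$ is $\ddb$-cohomologous over $M$ to a K\"ahler form on the blow-up. Choose a blow-up on which $F=\sum b_iD_i$ has simple normal crossing support, and put
\[
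\beta_i=-\frac{1+\operatorname{ord}_{D_i}\Omega}{b_i},\qquad \beta=\max_i\beta_i .
\]
Let $k+1$ be the largest number of components with $\beta_i=\beta$ that have a point in common, so that $0\leq k\leq n-1$. By Lemma \ref{l:push}, $\beta$ and $k$ are independent of the blow-up, and $\int_M\mu=\infty$ if and only if $\beta\geq0$. This condition is automatic in the anticanonical case $\operatorname{div}\Omega=-F$.

\subsection*{Existence and uniqueness of complete Calabi-Yau metrics}

\begin{mtheorem}\label{t:main}
Let $(\oM,f,\Omega)$ be a fibred model.
\begin{enumerate}
\item $M$ admits a complete Ricci-flat K\"ahler metric if and only if $\int_M\mu=\infty$. The volume form of every such metric is a constant multiple of $\mu$.
\item Suppose that $\int_M\mu=\infty$. For every K\"ahler form $\omega_0$ on $\oM$ and every $c>0$ there is exactly one complete K\"ahler metric of the form $\omega=\omega_0+\ddb\Phi$, $\Phi\in C^\infty(M)$, with $\omega^n=c\mu$.
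\item For this metric and $r\geq 1$, $\Vol B_r\sim r^{(2k+2)/(k+2)}$ if $\beta=0$, and $\Vol B_r\sim r^2$ if $\beta>0$.
\end{enumerate}
\end{mtheorem}

There is no growth condition on $\Phi$ in (ii). For $M=\C\times Y$ with $Y$ compact, uniqueness should be compared with Hein's Liouville theorem \cite{HeinL}, which applies to $\C^d\times Y$ for all $d$ but assumes that the metric is uniformly equivalent to a product. Under two topological assumptions, Theorem \ref{t:main} classifies all complete Ricci-flat K\"ahler metrics on $M$.

\begin{corollary}\label{c:calabi}
Suppose that $\int_M\mu=\infty$, that $h^{2,0}(\oM)=0$, and that the smooth fibres have $b^1=0$. Let $\mathcal K\subset H^2(M,\R)$ be the set of classes of all K\"ahler forms on $M$. Then $\omega\mapsto([\omega],\omega^n/\mu)$ is a bijection from the set of complete Ricci-flat K\"ahler metrics on $M$ onto $\mathcal K\times\R^+$.
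\end{corollary}

\begin{ex}\label{ex:pencil}
Let $s_\infty$ be \emph{any} nonzero anticanonical section on $\P^n$, let $s_0$ be a general one, and put $M=\{s_0=zs_\infty\}\subset\P^n\times\C$. This is smooth by Bertini's theorem, and $1/s_\infty$ extends by adjunction to a holomorphic volume form on $M$ of infinite volume. Resolving the closure of $M$ in $\P^n\times\P^1$ gives a fibred model. Theorem \ref{t:main} applies, and so does Corollary \ref{c:calabi} if $n\geq3$. If $\{s_\infty=0\}$ is reduced with simple normal crossings and has $k+1\leq n$ components, then the invariants are $\beta=0$ and $k$. Thus all of the growth exponents $1,\frac43,\frac32,\dots,\frac{2n}{n+1}$ occur.
\end{ex}

\subsection*{Linear volume growth and the asymptotic cylinder}
It is asked in \cite{HHN} whether a complete Calabi-Yau manifold of linear volume growth must be Gromov-Hausdorff asymptotic to a cylinder $\R\times X$, and whether $X$ can be noncompact or singular. Liang's examples \cite{Liang} have singular $X$. Assuming noncollapsing, Zhu \cite{Zhu} showed that every limit at infinity is a cylinder. Yan and Zhu \cite{YZ1,YZ2} proved uniqueness of the limit when one limit is smooth, under further hypotheses. On a fibred model neither noncollapsing nor smoothness needs to be assumed.

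\begin{mtheorem}\label{t:linear}
Let $(\oM,f,\Omega)$ be a fibred model and let $\omega$ be any complete Ricci-flat K\"ahler metric on $M$ with $\Vol B_r=O(r)$. Then $\beta=k=0$ and $\inf_{x}\Vol B_1(x)>0$. There exist a compact metric space $X$ and $\delta>0$ such that the level sets of $t$, with the distance restricted from $M$, satisfy
\[
d_{GH}(\{t=T\},X)=O(e^{-\delta T}).
\]
Every pointed Gromov-Hausdorff limit of $(M,\omega,x_j)$ with $x_j\to\infty$ is isometric to $\R\times X$.
\end{mtheorem}

The cross-section can be identified when the singularities of $F$ are mild.

\begin{mtheorem}\label{t:canonical}
Suppose that $\operatorname{div}\Omega=-F$ and that $F$ is normal with canonical singularities. Then the metric of Theorem \textup{\ref{t:main}(ii)} has linear volume growth. Its cross-section $X$ is the product of a circle with the metric completion of $(F_{\rm reg},\omega_F)$, where $\omega_F\in[\omega_0|_F]$ is the Ricci-flat metric with bounded potentials of Eyssidieux, Guedj and Zeriahi \cite{EGZ}.
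\end{mtheorem}

This applies in Example \ref{ex:pencil} whenever $\{s_\infty=0\}$ has isolated canonical singularities, for instance to nodal quintic threefolds and to all quartic surfaces with rational double points.

\subsection*{A fibration theorem}
In \cite[Thm C(iii)]{HHN} the compactification of an ACyl Calabi-Yau manifold is shown to fibre over $\P^1$ if $b^1(D)=0$, with $D$ as below. The case $b^1(D)>0$ is left open \cite[Rem 1.5(iii)]{HHN}, since the obstruction groups can then be nonzero. We show that the obstruction classes vanish nevertheless.

\begin{mtheorem}\label{t:fibre}
Let $\oM$ be a compact K\"ahler orbifold of dimension $n\geq 2$ and let $\oD\in|{-K_{\oM}}|$ be an orbifold divisor with smooth complement. Suppose that the normal bundle of $\oD$ is $(\C\times D)/\langle\iota\rangle$, where $D$ is a compact connected complex manifold, and $\iota$ is an automorphism of $D$ of order $m$ which acts on $\C$ by $e^{2\pi i/m}$. Then there is a holomorphic map $f:\oM\to\P^1$ with connected fibres such that $f^*(\infty)=m\oD$.
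\end{mtheorem}

These are exactly the hypotheses of \cite[Thm D]{HHN}. Resolving the singularities of $\oM$, which lie on $\oD$, produces a fibred model with $\beta=k=0$. In particular, Theorem \ref{t:main} applies to every simply-connected irreducible ACyl Calabi-Yau manifold of dimension $n>2$.

\subsection*{Concluding remarks}
We do not know whether every complete simply-connected irreducible Calabi-Yau manifold of linear volume growth and dimension $n>2$ comes from a fibred model. By Theorem \ref{t:linear} this would settle the question of \cite{HHN} for such manifolds; Theorem \ref{t:fibre} gives it only for ACyl metrics. Our method also says little about curvature. Where the constructions of \cite{HHN,Hein,Liang} apply, they describe the end more precisely than we do.

\section{Basic properties of fibred models}\label{s:basic}

Fix a fibred model and a K\"ahler form $\omega_0$ on $\oM$, and put
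\[
V=\int_{F_z}\omega_0^{n-1},\qquad \tau=\log(1+|z|^2),\qquad \nu=\frac1{nV}f_*\mu,\qquad \lambda(t)=e^{2\beta t}t^k .
\]
Choose an integer $N\geq1$ with $-NF\leq\operatorname{div}\Omega\leq NF$, so that
\begin{equation}\label{e:N}
C^{-1}e^{-N\tau}\omega_0^n\leq\mu\leq Ce^{N\tau}\omega_0^n .
\end{equation}
If $w$ is a coordinate centred at any point of $\P^1$, the \L ojasiewicz inequality gives
\begin{equation}\label{e:loj}
|dw|_{\omega_0}\geq|w|^C\quad\text{near the fibre }\{w=0\}.
\end{equation}
For every K\"ahler metric $\omega$ on $M$, the function $t$ is harmonic on $\{z\neq0\}$ and
\begin{equation}\label{e:trace}
n\,dt\wedge d\theta\wedge\omega^{n-1}=|\nabla t|^2\omega^n .
\end{equation}

\subsection{Integration over the fibres}
The following asymptotics are standard.

\begin{lemma}\label{l:push}
We have $\nu\sim\lambda(t)\,dt\wedge d\theta$ for $t\gg1$. If $\beta=k=0$, then $\frac{d}{dT}\int_{t\leq T}\mu$ converges at an exponential rate to a positive constant.
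\end{lemma}

\begin{proof}
On a normal crossing model, cover $F$ by finitely many charts in which $1/z=x_1^{b_1}\cdots x_p^{b_p}$. Put $s_i=-b_i\log|x_i|$, so that $t=\sum s_i$. Up to a smooth positive factor, $\mu$ is the product of $e^{2\sum\beta_is_i}ds_1\cdots ds_p$ with Lebesgue measure in $\arg x_1,\dots,\arg x_p$ and in the other coordinates. The angular measure pushes forward to a multiple of $d\theta$. The integral of $e^{2\sum\beta_is_i}$ over the simplex $\{\sum s_i=t,\ s_i\geq0\}$ is $\sim e^{2\beta't}t^{k'}$, where $\beta'$ is the largest $\beta_i$ in the chart and occurs $k'+1$ times. This proves the first claim.

If $\beta=k=0$, use a partition of unity. Charts in which all $\beta_i<0$ contribute exponentially little. In the other charts, say $\beta_1=0$ and $\beta_i<0$ for $i\geq2$. The region $\sum_{i\geq2}s_i>t/2$ again contributes exponentially little. Outside it $|x_1|\leq e^{-t/(2b_1)}$, so we may set $x_1=0$ in the smooth factor, up to an exponentially small error. The resulting integral converges exponentially.
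\end{proof}

Let $\Phi\in C^\infty(M)$ be such that $\omega_\Phi=\omega_0+\ddb\Phi$ is positive on the smooth fibres. Its fibrewise Monge-Amp\`ere energy is the function
\[
E(\Phi)(z)=\frac1{nV}\sum_{j=0}^{n-1}\int_{F_z}\Phi\,\omega_\Phi^j\wedge\omega_0^{n-1-j}
\]
on the set of regular values of $f$. This is the mean of $\Phi$ with respect to a probability measure on $F_z$ that dominates $\omega_0^{n-1}/(nV)$. Clearly $E(\Phi+v)=E(\Phi)+v$ if $v$ is a function of $z$. Since $f_*$ commutes with $\ddb$, we have the familiar identity
\begin{equation}\label{e:energy}
\ddb E(\Phi)=\frac1{nV}f_*(\omega_\Phi^n-\omega_0^n)\quad\text{as currents on }\C .
\end{equation}

To solve this linear equation, let $\xi$ be a real $2n$-form with $|\xi|\leq\Lambda\omega_0^n$ and define
\[
\deg\xi=\frac1{2\pi nV}\int_M\xi,\qquad G_\xi(z)=\frac1{2\pi nV}\int_M\log\frac{|z-f|^2}{1+|f|^2}\;\xi .
\]
The functions $\log\frac{|z-f|^2}{(1+|z|^2)(1+|f|^2)}$ on $\oM$, $z\in\C$, are $C\omega_0$-plurisubharmonic (psh) with supremum zero. They are therefore bounded in $L^1$, and so
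\begin{equation}\label{e:G}
\ddb G_\xi=\frac1{nV}f_*\xi,\qquad |G_\xi-(\deg\xi)\tau|\leq C\Lambda .
\end{equation}

\subsection{Plurisubharmonic functions on the fibres}
If $u\geq0$ is a continuous $\omega_0$-psh function on a smooth fibre, then
\begin{equation}\label{e:mean}
\sup_{F_z}u\leq C\Big(1+\int_{F_z}u\,\omega_0^{n-1}\Big)
\end{equation}
with $C$ independent of $z$. Indeed, in a coordinate ball of $\oM$ we can add a bounded nonnegative potential of $\omega_0$ to $u$, and apply the mean value inequality for subharmonic functions on minimal submanifolds of Euclidean space \cite{MS}.

We also need a Skoda inequality whose exponent is independent of the fibre. For normal irreducible fibres such inequalities are due to Di Nezza, Guedj and Guenancia \cite{DGG}, and rescaled versions for reducible degenerations are due to Li \cite{Li} and Cao \cite{Cao}. The form stated here is proved in Appendix \ref{app}.

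\begin{prop}\label{p:skoda}
\begin{enumerate}
\item Let $w$ be a coordinate centred at a point of $\P^1$, and write $Y_w$ for the fibres of $f$ near it. Put $\ell=1$ if $Y_0$ is reduced and irreducible, and $\ell=|{\log|w|}|$ otherwise. There exist $a,C>0$ such that
\[
\int_{Y_w}e^{-a\psi}\omega_0^{n-1}\leq e^{C\ell}
\]
for all small $w\neq0$ and all smooth $\omega_0$-psh functions $\psi$ on $Y_w$ with $\sup\psi=0$.
\item There exist $a,C>0$ such that $\int_Me^{-a\psi}\omega_0^n\leq C$ for every $\psi\in C^\infty(M)$ whose restriction to each smooth fibre is $\omega_0$-psh with nonnegative supremum.
\end{enumerate}
\end{prop}

We will combine this with B\l ocki's form of the Alexandrov maximum principle \cite{Blocki}.

\begin{lemma}\label{l:abp}
Let $u:\{|x|\leq r\}\subset\C^d\to(-\infty,\infty]$, $r\leq1$, be continuous, smooth where it is finite, and have a finite minimum at $0$. Let $\alpha$ be a positive $(1,1)$-form on $\{u<\infty\}$ with $\alpha\geq\ddb(u+|x|^2)$. Then
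\[
\int_{\{u\leq u(0)+1\}}(\det\alpha)^2\,dx\geq c_d\,r^{2d}.
\]
\end{lemma}

\begin{proof}
Put $v=u+|x|^2$. For $p\in\R^{2d}$ with $|p|<r$, the function $v-p\cdot x$ has an interior minimum. At this point $Dv=p$, $D^2v\geq0$ and $u\leq u(0)+1$. Wherever $D^2v\geq0$ we have $\det D^2v\leq4^d\det(v_{j\bar l})^2\leq4^d(\det\alpha)^2$. Now apply the area formula to $Dv$.
\end{proof}

\subsection{Consequences of completeness}
Recall from \cite{Yau76} that on a complete noncompact manifold with ${\rm Ric}\geq0$,
\begin{equation}\label{e:CY}
\Vol B_R(x)\geq c_nR\,\Vol B_1(x)\qquad(R\geq1).
\end{equation}
The next proposition explains why no asymptotic hypotheses are needed in Theorem \ref{t:main}. It also reduces part (i) of that theorem to part (ii).

\begin{prop}\label{p:grad}
Let $\omega$ be a complete Ricci-flat K\"ahler metric on $M$. Then $|\nabla t|$ is bounded on $\{t\geq1\}$, $\omega^n$ is a constant multiple of $\mu$, and $\int_M\mu=\infty$.
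\end{prop}

\begin{proof}
All fibres have the same volume, so \eqref{e:trace} gives $\int_{1\leq t\leq T}|\nabla t|^2\leq CT$. Let $t^*(r)$ be the maximum of $t$ on $\bar B_r$. Since $t$ is positive and harmonic outside a compact set, the Cheng-Yau estimate \cite{CY} gives $|\nabla\log t|\leq C/r$ on $\partial B_r$ for $r\gg1$. Hence $t^*(2r)\leq Ct^*(r)$.

For $x\in\partial B_r$, the function $|\nabla t|^2$ is subharmonic on $B_{r/2}(x)$, and this ball has volume at least $cr$ by \eqref{e:CY} and volume comparison. The mean value inequality \cite{LS} yields
\[
|\nabla t|^2(x)\leq Ct^*(2r)/r\leq Ct^*(r)/r .
\]
Integrating along minimising geodesics we get $t^*(r)\leq C+C\sqrt{r\,t^*(r)}$. Thus $t^*(r)\leq Cr$, and $|\nabla t|\leq C$.

The function $g=\log(\omega^n/\mu)$ is pluriharmonic. It is therefore constant on the fibres and descends to a harmonic function on $\C$. Pushing \eqref{e:trace} forward and using Lemma \ref{l:push} gives $1\leq Ce^{g}\lambda(t)$, so $g\geq-C\log|z|$ for large $z$. Hence $g$ is constant. The total volume is infinite by \eqref{e:CY}.
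\end{proof}

We end this section with some notation. Given a K\"ahler metric on $M$, put $h=|\nabla t|^2$. Fix $T_0$ so large that $f$ is a submersion on $\{t\geq T_0\}$, and let $\Sigma=\{t=T_0\}$, which is connected. The flow of $\nabla t/h$ identifies $\{t\geq T_0\}$ with $[T_0,\infty)\times\Sigma$. Since $t$ is harmonic,
\begin{equation}\label{e:flux}
d\mathrm{vol}=h^{-1}\,dt\,d\sigma,
\end{equation}
where $\sigma$ is $|\nabla t|$ times the area measure of $\Sigma$.

\section{Existence and uniqueness}\label{s:exist}

\subsection{Discussion and overview}
Throughout this section $\int_M\mu=\infty$, so $\lambda(t)\geq1$ for $t\geq1$. After scaling $\Omega$ we may take $c=1$ in Theorem \ref{t:main}. We write $\Delta_\omega=\tr_\omega\ddb$. The analytic result is as follows.

\begin{theorem}\label{t:analytic}
There exist a cut-off function $\chi(z)$, equal to $0$ near the finite critical values of $f$ and to $1$ near infinity, and a function $\varphi\in C^\infty(M)$, such that $\omega=\omega_0+\chi\nu+\ddb\varphi$ is a K\"ahler form with $\omega^n=\mu$. Moreover, for some constants $K,C$,
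\begin{gather}
E(\varphi)=K\tau+O(1),\qquad -C\leq\varphi\leq C(1+\tau),\qquad \tr_\omega\omega_0\leq e^{C(1+\tau)},\label{e:bounds}\\
|\nabla t|^2\leq C/\lambda(t)\quad\text{for }t\gg1.\label{e:schwarz}
\end{gather}
\end{theorem}

We first deduce the existence statement and the volume growth in Theorem \ref{t:main}, then prove Theorem \ref{t:analytic}, and finally turn to uniqueness and Corollary \ref{c:calabi}.

\subsection{Completeness and volume growth}
The smooth form $\chi\nu$ is $\ddb$-exact on $\C$, so $\omega=\omega_0+\ddb\Phi$ for some $\Phi$. Put
\[
\rho(T)=\int_{T_0}^T\sqrt{\lambda}\,dt,\qquad A(T)=\int_{T_0}^T\lambda\,dt .
\]
By \eqref{e:schwarz}, the function $\rho(t)$, extended by zero, is Lipschitz. It is also proper, so $\omega$ is complete. Moreover $B_{c\rho(T)}\subset\{t\leq T\}$, and Lemma \ref{l:push} gives $\Vol B_{c\rho(T)}\leq CA(T)$ for $T\gg1$.

Conversely, consider the gradient lines of $t$ between the levels $T_0$ and $T$. By \eqref{e:flux}, \eqref{e:schwarz} and Lemma \ref{l:push}, the $\sigma$-integral of their lengths is
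\[
\iint h^{-1/2}\,dt\,d\sigma=\int_{T_0\leq t\leq T}h^{1/2}\dv\leq C\rho(T).
\]
So half of them, measured by $\sigma$, lie in $B_{C\rho(T)}$. Since $h^{-1}\geq c\lambda$, these lines fill a volume of at least $cA(T)$. Finally, $A\sim\rho^{(2k+2)/(k+2)}$ if $\beta=0$ and $A\sim\rho^2$ if $\beta>0$. This proves Theorem \ref{t:main}(iii).

\subsection{Proof of the analytic existence theorem}
Let $a$ be the exponent in Proposition \ref{p:skoda}(ii). Since $\int_M\mu=\infty$, we can choose $\chi$, with $0\leq\chi\leq 1$, vanishing on so large a disc that
\[
K:=\deg\big((1-\chi)\mu-\omega_0^n\big)>2N/a .
\]
For $\epsilon>0$ put
\[
\mu_\epsilon=(1+\epsilon|z|^2)^{-N}\mu,\qquad \nu_\epsilon=(1+\epsilon|z|^2)^{-N}\nu,\qquad K_\epsilon=\deg\big((1-\chi)\mu_\epsilon-\omega_0^n\big).
\]
Then $K_\epsilon\to K$, and we take $\epsilon$ so small that $aK_\epsilon>2N$. Constants are independent of $\epsilon$ unless they carry it as a subscript.

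\subsubsection*{Step 1: Compact approximations}
The form $\ddb\tau$ extends to a smooth semipositive form on $\oM$ of square zero. Put $T_\epsilon=\deg(\mu_\epsilon-\omega_0^n)\geq K_\epsilon>0$. The K\"ahler form $\omega_0+T_\epsilon\ddb\tau$ then has total volume $\int\mu_\epsilon$. Also, $\mu_\epsilon$ is a smooth positive volume form on $\oM$ times the squared norm of a holomorphic section of $K_{\oM}+NF$ that has no zeros on $M$. For such right-hand sides, Yau \cite[Thm 3]{Yau} solves the Monge-Amp\`ere equation by a bounded function which has bounded complex Hessian and is smooth off the zero set. We obtain K\"ahler forms $\omega_\epsilon=\omega_0+\ddb\Phi_\epsilon$ on $M$ with
\[
\omega_\epsilon^n=\mu_\epsilon,\qquad \Phi_\epsilon=T_\epsilon\tau+O_\epsilon(1),\qquad \omega_\epsilon\leq C_\epsilon\omega_0 .
\]
By \eqref{e:energy} and \eqref{e:G}, $E(\Phi_\epsilon)-G_{\mu_\epsilon-\omega_0^n}$ is bounded and harmonic on $\C$. We add a constant to $\Phi_\epsilon$ to make it vanish. Put $\varphi_\epsilon=\Phi_\epsilon-G_{\chi\mu_\epsilon}$. Then $\varphi_\epsilon$ is smooth on $M$, and
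\begin{equation}\label{e:approx}
\omega_\epsilon=\omega_0+\chi\nu_\epsilon+\ddb\varphi_\epsilon,\qquad \varphi_\epsilon=K_\epsilon\tau+O_\epsilon(1),\qquad |E(\varphi_\epsilon)-K_\epsilon\tau|\leq C .
\end{equation}
The last bound is uniform because $E(\varphi_\epsilon)=G_{(1-\chi)\mu_\epsilon-\omega_0^n}$ and $1-\chi$ has compact support.

\subsubsection*{Step 2: The lower bound}
By \eqref{e:approx}, $\sup_{F_z}\varphi_\epsilon\geq K_\epsilon\tau-C$ on each smooth fibre. Proposition \ref{p:skoda}(ii) applied to $\varphi_\epsilon-K_\epsilon\tau+C$ therefore gives
\[
\int_Me^{-a\varphi_\epsilon+2N\tau}\omega_0^n\leq C .
\]
Since $\varphi_\epsilon\to+\infty$ along $F$, it attains its minimum $m_\epsilon$ in $M$. Around a minimum point take a coordinate ball of $\oM$, of a fixed radius, on which $\ddb|x|^2\leq\omega_0\leq C\ddb|x|^2$. This ball is allowed to meet $F$. As $\chi\nu_\epsilon\geq0$, Lemma \ref{l:abp} applies with $u=\varphi_\epsilon$ and $\alpha=\omega_\epsilon$. Using \eqref{e:N}, we find
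\[
c\leq\int_{\{\varphi_\epsilon\leq m_\epsilon+1\}}e^{2N\tau}\omega_0^n\leq Ce^{a(m_\epsilon+1)} .
\]
Hence $\varphi_\epsilon\geq-C_0$ for a uniform constant $C_0$.

\subsubsection*{Step 3: The upper bound}
Because $\varphi_\epsilon+C_0\geq0$,
\[
\frac1{nV}\int_{F_z}(\varphi_\epsilon+C_0)\,\omega_0^{n-1}\leq E(\varphi_\epsilon)+C_0\leq C(1+\tau).
\]
By \eqref{e:mean}, $\varphi_\epsilon\leq C(1+\tau)$ on the smooth fibres, and hence everywhere.

\subsubsection*{Step 4: Second derivatives}
On $M$ we have ${\rm Ric}(\omega_\epsilon)=N\ddb\log(1+\epsilon|z|^2)\geq0$. Put $e_\epsilon=\tr_{\omega_\epsilon}\omega_0$. The Chern-Lu inequality and \eqref{e:approx} give
\begin{equation}\label{e:CL}
\Delta_{\omega_\epsilon}\log e_\epsilon\geq-Be_\epsilon,\qquad \Delta_{\omega_\epsilon}\varphi_\epsilon\leq n-e_\epsilon,
\end{equation}
where $B\geq 0$ depends only on the curvature of $\omega_0$. From $\omega_\epsilon\leq C_\epsilon\omega_0$ and \eqref{e:N} we have $e_\epsilon\leq C_\epsilon e^{2N\tau}$. Thus, for $L=B+1+a$, the function $\log e_\epsilon-L\varphi_\epsilon$ tends to $-\infty$ along $F$. At its maximum, $e_\epsilon\leq Ln$ by \eqref{e:CL}. Steps 2 and 3 now imply
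\[
e_\epsilon\leq Ce^{L\varphi_\epsilon}\leq e^{C(1+\tau)} .
\]
Together with the equation, this makes the $\omega_\epsilon$ uniformly equivalent to $\omega_0$ on compact subsets of $M$. By the Evans-Krylov and Schauder estimates, a subsequence of the $\varphi_\epsilon$ converges smoothly on compact sets as $\epsilon\to0$. The limit $\varphi$ solves $\omega^n=\mu$ and satisfies \eqref{e:bounds}.

\subsubsection*{Step 5: The Schwarz lemma}
It remains to prove \eqref{e:schwarz}. We work where $t\gg1$. Up to a constant factor, $h=|\nabla t|^2$ is the squared norm of the nowhere vanishing holomorphic form $dz/z$. Since $\omega$ is Ricci-flat, $\Delta_\omega\log h\geq0$. By \eqref{e:bounds} we have the crude bound $\log(\lambda h)\leq Ct$.

Choose $c>0$ with $\nu\geq c\lambda\,dt\wedge d\theta$. Given $T\gg1$, let $q(t)$ solve $q''=c\lambda$ with $q(T)=q'(T)=0$. Then $q\geq\frac c2(t-T)^2$, and
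\[
\Delta_\omega(\varphi+q)\leq n-c\lambda h+\tfrac12q''h=n-\tfrac c2\lambda h .
\]
On the compact set $\{T/2\leq t\leq2T\}$ consider
\[
Q=\log(\lambda h)-\frac{L'}T(\varphi+q).
\]
On the boundary, $Q\leq CT-\frac{L'}T(\frac c8T^2-C)$. We fix $L'$, independently of $T$, so that this is negative for all large $T$. At an interior maximum,
\[
0\geq\Delta_\omega Q\geq-\frac k{2t^2}h+\frac{L'}T\Big(\frac c2\lambda h-n\Big).
\]
Since $\lambda\geq1$, this forces $\lambda h\leq4n/c$ there once $T$ is large. As $\varphi+q\geq-C$, we have $Q\leq C$ in either case. On $\{t=T\}$ we have $q=0$ and $\varphi\leq CT$, so $\lambda h\leq C$. This proves Theorem \ref{t:analytic}. \qed

\subsection{Uniqueness}
Let $\omega=\omega_0+\ddb\Phi$ be the metric just constructed, and let $\omega'=\omega_0+\ddb\Phi'$ be any complete K\"ahler metric with $\omega'^n=\mu$. We first claim that
\begin{equation}\label{e:osc}
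\osc_{F_z}\Phi'\leq Ct\qquad(t\gg1).
\end{equation}
Apply \eqref{e:trace} to $\omega'$ and to $\omega_0$. By Proposition \ref{p:grad}, \eqref{e:N} and \eqref{e:loj}, we get $\omega'^{n-1}\leq e^{Ct}\omega_0^{n-1}$ on $F_z$. By \eqref{e:loj} and the implicit function theorem, each point of $F_z$ is the centre of a coordinate ball in $F_z$ of radius $e^{-Ct}$ on which $\ddb|x|^2\leq\omega_0\leq C\ddb|x|^2$. Lemma \ref{l:abp} shows that $\{\Phi'\leq\min_{F_z}\Phi'+1\}\subset F_z$ has $\omega_0$-volume at least $e^{-Ct}$. Now \eqref{e:osc} follows from Proposition \ref{p:skoda}(i). The same bound holds for $\Phi$.

By \eqref{e:energy}, $E(\Phi')-E(\Phi)$ is a harmonic function of $z$. Subtracting it from $\Phi'$ changes neither $\omega'$ nor \eqref{e:osc}, so we may assume that it vanishes. Put $u=\Phi'-\Phi$ and
\[
J_j(z)=\int_{F_z}u\,\omega'^j\wedge\omega^{n-1-j}\qquad(0\leq j\leq n-1).
\]
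The cocycle property of the energy says that $\sum J_j=nV(E(\Phi')-E(\Phi))=0$. In particular $u$ has a zero on every smooth fibre, so $|u|\leq Ct$ for $t\gg1$. Integration by parts gives $J_0\geq J_1\geq\dots\geq J_{n-1}$, and therefore
\begin{equation}\label{e:J}
0\leq J_0\leq J_0-J_{n-1}=\int_{F_z}i\partial u\wedge\db u\wedge S_{n-2},\qquad S_p:=\sum_{j=0}^p\omega'^j\wedge\omega^{p-j}.
\end{equation}

On $M$ we have $\ddb u\wedge S_{n-1}=\omega'^n-\omega^n=0$. Let $\zeta(t)$ equal $1$ for $t\leq R$ and $0$ for $t\geq2R$, with $|\zeta'|\leq 2/R$. Multiplying by $\zeta^2u$ and integrating by parts yields
\[
\int_M\zeta^2\,i\partial u\wedge\db u\wedge S_{n-1}\leq4\int_Mu^2\,i\partial\zeta\wedge\db\zeta\wedge S_{n-1}\leq CR,
\]
because $\int_{F_z}S_{n-1}=nV$. By \eqref{e:schwarz}, $S_{n-1}\geq\omega\wedge S_{n-2}\geq c\,dt\wedge d\theta\wedge S_{n-2}$ on $\{t\geq T_0\}$. So \eqref{e:J} gives
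\begin{equation}\label{e:Jint}
\int_{T_0}^R\int_0^{2\pi}J_0\,d\theta\,dt\leq CR .
\end{equation}
On the other hand, $\ddb J_0=f_*(\omega'\wedge\omega^{n-1}-\omega^n)$ as currents on $\C$, and this is nonnegative by the inequality of arithmetic and geometric means. If it were nonzero, the circular means of $J_0$ would grow at least linearly in $t$, contradicting \eqref{e:Jint}. Thus the two means agree everywhere, which implies $\omega'=\omega$. The proof of Theorem \ref{t:main} is complete. \qed

\begin{proof}[Proof of Corollary \ref{c:calabi}]
Since $h^{2,0}(\oM)=0$, $\oM$ is projective and $H^2(\oM,\R)$ is spanned by divisor classes. The sheaf $R^1f_*\mathcal O_M\cong R^1f_*K_M$ on $\C$ is torsion-free \cite{Kollar} and vanishes generically. Hence $H^1(M,\mathcal O_M)=0$, and exact real $(1,1)$-forms on $M$ are $\ddb$-exact. By Theorem \ref{t:main}, it suffices to extend a given $\kappa\in\mathcal K$ to a K\"ahler class on some blow-up of $\oM$ with centres over $F$.

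By the global invariant cycle theorem \cite[Thm 4.1.1]{Deligne}, some $\alpha\in H^2(\oM,\R)$ agrees with $\kappa$ on the smooth fibres. As these have $b^1=0$, the Leray spectral sequence shows that the two classes agree on the union of the smooth fibres in $M$. After adding to $\alpha$ a combination of components of singular fibres, we get $\alpha|_M=\kappa$.

The Nakai criterion for real classes \cite[Thm 2.3.18]{Laz} shows that $\alpha$ is ample on each fibre over $\C$. A rational class that is ample on one fibre is ample on all but finitely many \cite[Thm 1.2.17]{Laz}. Apply this to the vertices of a small rational simplex around $\alpha$, and treat the remaining fibres one at a time. It follows that all classes near $\alpha$ are ample on every fibre over $\C$. So for small $\epsilon>0$, the class $\alpha-\epsilon[\omega_0]$ is a positive combination of classes of line bundles that are very ample on $M$. Resolve the corresponding rational maps on $\oM$ by blowing up over $F$. On the blow-up, $\kappa-\epsilon[\omega_0]|_M$ extends to a semipositive class and $\epsilon[\omega_0]|_M$ extends to a K\"ahler class. Their sum is the required extension.
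\end{proof}

\section{The asymptotic cylinder}\label{s:cyl}

\subsection{Proof of Theorem \ref{t:linear}}
We study the quantity $\int_{t=T}|\nabla t|^3$. Its monotonicity was used by Yan and Zhu \cite{YZ2}, following Colding and Minicozzi \cite{CM}. Here Lemma \ref{l:push} and the Poincar\'e inequality take the place of their \L ojasiewicz-Simon inequality, which requires a smooth limit. By Proposition \ref{p:grad}, $h=|\nabla t|^2$ is bounded on the end and $d\mathrm{vol}$ is a constant multiple of $\mu$. The letter $\delta$ denotes a positive constant that may decrease from line to line.

\subsubsection*{Step 1: Sublinear diameter growth}
Sormani \cite[Thm 1]{Sormani} proved that if ${\rm Ric}\geq0$ and the volume growth is linear, then the level sets $\{b=R\}$ of a Busemann function have diameter $o(R)$ as $R\to\infty$. Since $M$ has one end, the sets $\{b\leq R\}$ are bounded, and it follows that $\diam\partial B_r=o(r)$. Hence $t=t^*(r)+o(r)$ on $\partial B_r$, with $t^*(r)\leq Cr$ as in Proposition \ref{p:grad}.

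The Cheng-Yau estimate gives $|\nabla t|\leq Ct^*(2r)/r$ on $B_{2r}\setminus B_r$. Computing the flux of $\nabla t$ with a cut-off function on this annulus, we get
\[
0<\sigma(\Sigma)\leq Cr^{-2}\,t^*(2r)\Vol B_{2r}\leq Ct^*(2r)/r .
\]
Thus $t\sim r$ and $\Vol\{t\leq T\}\sim T$. By Lemma \ref{l:push}, $\beta=k=0$.

We claim that $\diam\{t=T\}=o(T)$. Otherwise, for some $\epsilon>0$ and arbitrarily large $T$, this level set meets both $\partial B_r$ and $\partial B_{(1+\epsilon)r}$, where $r\sim T$. Since $t^*$ is monotone, $t=T+o(T)$ on the annulus between these spheres, so the annulus has volume $o(T)$. But it contains a ball of radius $\epsilon r/2$, whose volume is at least $c_\epsilon r$. This is a contradiction.

\subsubsection*{Step 2: Decay of the Hessian}
Rescale $\omega$, and multiply $d\mathrm{vol}$ and $\sigma$ by a common constant. By \eqref{e:flux} and Lemma \ref{l:push} we can arrange that
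\begin{equation}\label{e:norm}
\sigma(\Sigma)=1,\qquad \int_\Sigma h^{-1}(T,\cdot)\,d\sigma=1+O(e^{-\delta T}).
\end{equation}
Put $y(T)=\int_\Sigma(h(T,\cdot)-1)\,d\sigma$. Then $y'(T)$ is the flux of $\nabla h$ through $\{t=T\}$, and $\operatorname{div}\nabla h=2|\nabla^2t|^2$ by Bochner's formula. So $y$ is convex. It is also bounded, and therefore
\begin{equation}\label{e:y}
-y'(T)=2\int_{t\geq T}|\nabla^2t|^2,\qquad \int_\Sigma\frac{(h-1)^2}h(T,\cdot)\,d\sigma=y(T)+O(e^{-\delta T}).
\end{equation}
The second identity follows from \eqref{e:norm}. In particular $y$ is nonincreasing and nonnegative.

Let $1\leq d\leq T/2$, and suppose that all level sets in $S=\{T-d\leq t\leq T\}$ have diameter at most $d$. The gradient lines crossing $S$ have mean length $\int_Sh^{1/2}\leq Cd$. Hence $S$ lies in a ball $B$ of radius $Cd$, and $t\geq T-(C_1-1)d$ on $B$ for a constant $C_1$, provided that $C_1d\leq T/2$. By \eqref{e:norm}, the mean of $h$ over $S$ is $1+O(e^{-\delta T})$. Using \eqref{e:y}, the Poincar\'e inequality on $B$ \cite{Buser}, and the convexity of $y$, we obtain
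\begin{align*}
d\cdot y(T)&\leq\int_S(h-1)^2+Cde^{-\delta T}\leq Cd^2\int_B|\nabla^2t|^2+Cde^{-\delta T}\\
&\leq Cd\,\big(y(T-C_1d)-y(T)\big)+Cde^{-\delta T}.
\end{align*}
So there is a constant $\vartheta<1$, independent of $d$ and $T$, such that
\begin{equation}\label{e:iterate}
y(T)\leq\vartheta\,y(T-C_1d)+Ce^{-\delta T}.
\end{equation}
By Step 1, for any small $\epsilon>0$ we may take $d=\epsilon T$ when $T$ is large. Iteration gives $y=O(T^{-j})$ whenever $\vartheta<(1-C_1\epsilon)^j$, and hence for every $j$. By \eqref{e:y} and the Cauchy-Schwarz inequality on slabs of unit width,
\[
\eta(T):=\int_{t\geq T}\big(|\nabla^2t|+|h-1|\big)
\]
also decays faster than every power of $T$. Once we know that the level sets have bounded diameter, we can take $d$ constant in \eqref{e:iterate} and conclude that $\eta$ decays exponentially.

\subsubsection*{Step 3: Bounded diameter and noncollapsing}
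We compare distances along the gradient flow by means of the segment inequality, in the manner of Colding and Naber \cite{CN}. Let $W=[-1,1]\times\Sigma$, with the measure $ds\,d\sigma$. The map $(s,x)\mapsto(T+s,x)$ identifies $W$ with $W_T=\{|t-T|\leq1\}$ and this measure with $h\dv$. Let $d_T$ be the pullback to $W$ of the distance of $M$.

By the first variation formula, $|\partial_Td_T(p,q)|$ is bounded almost everywhere by the integral of $|\nabla^2t|$ along a minimising geodesic, plus the values of $|\nabla t/h-\nabla t|=|h-1|h^{-1/2}$ at the two endpoints. The set $W_T$ lies in a ball of radius $o(T)$ and volume $O(T)$. So the segment inequality \cite[Thm 2.11]{CC} and the bound $h\leq C$ give
\begin{equation}\label{e:dT}
\|\partial_Td_T\|_{L^1(W\times W)}\leq CT^2\eta(T/2).
\end{equation}
The right-hand side is integrable, so $\|d_T\|_{L^1}\leq C$. Hence there are points $p_T\in W_T$ with $\int_{W_T}d(p_T,\cdot)\,h\dv\leq C$. For $R\geq1$ it follows that
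\begin{gather*}
d(p_T,p_{T'})\leq C(1+|T-T'|),\qquad \Vol B_R(p_T)\geq cR,\\
\Vol(W_T\setminus B_R(p_T))\leq C/R+\eta(T-1).
\end{gather*}
For the first bound, note that $W_T\cap W_{T'}$ has $h\dv$-measure at least $1$ if $|T-T'|\leq1$. The other two follow from Chebyshev's inequality, volume comparison and \eqref{e:CY}.

Suppose that $x\in W_T$ and $d(x,p_T)=R$, where $1\ll R\ll T$. For a small fixed $c_1>0$, the ball $B_{c_1R}(x)$ is covered by at most $R$ sets $W_{T'}$ with $|T'-T|\leq Cc_1R$, and it is disjoint from the corresponding balls $B_{R/2}(p_{T'})$. Its volume is therefore at most $C+R\,\eta(T-R)$. By volume comparison it is also at least $c\Vol B_R(p_T)\geq cR$. If we fix $R$ large, these bounds are incompatible for all large $T$. Since $W_T$ is connected, we conclude that $W_T\subset B_R(p_T)$. Thus the level sets have bounded diameter, $M$ is noncollapsed, and $\eta$ decays exponentially.

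\subsubsection*{Step 4: Convergence}
Let $T\leq T'\leq T+1$. By \eqref{e:dT}, both $\|d_T-d_{T'}\|_{L^1}$ and $\eta(T-1)$ are at most $\epsilon:=Ce^{-\delta T}$. Put $r=\epsilon^{1/(8n)}$. By noncollapsing, every $r$-ball for $d_T$ or $d_{T'}$ centred in $\{|s|\leq\frac12\}\subset W$ has measure at least $cr^{2n}-\epsilon\geq c\epsilon^{1/4}$. Call $p=(s,x)\in W$ \emph{good} if
\[
\int_W|d_T-d_{T'}|(p,\cdot)\leq\sqrt\epsilon\qquad\text{and}\qquad\int_{T-1}^{T+2}|h^{-1/2}-1|(t,x)\,dt\leq\sqrt\epsilon .
\]
The other points have measure $O(\sqrt\epsilon)$, because $|h^{-1/2}-1|\,h\leq C|h-1|$.

Let $P$ be the set of good points with $|s|\leq r\sup|\nabla t|$. Every $r$-ball centred on $\{0\}\times\Sigma$ meets $P$. Conversely, every point of $P$ is joined to $\{0\}\times\Sigma$ by a gradient line of length $O(r)$. So these two sets are at Hausdorff distance $O(r)$ for both metrics.

Let $p,p'\in P$. The points $q$ at which $|d_T-d_{T'}|(p,q)$ or $|d_T-d_{T'}|(p',q)$ exceeds $r$ have measure at most $2\sqrt\epsilon/r\ll\epsilon^{1/4}$. We can therefore choose $q$ outside this set with $d_T(p,q)\leq r$, and the triangle inequality gives $d_{T'}(p,p')\leq d_T(p,p')+4r$. The same holds with $T$ and $T'$ exchanged. Hence
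\[
d_{GH}(\{t=T\},\{t=T'\})\leq Cr .
\]
Summing these bounds shows that the level sets converge exponentially to a compact metric space $X$.

Finally, let $x_j\to\infty$. On balls of any fixed radius about $x_j$, the harmonic functions $t-t(x_j)$ have bounded gradient, and the mean squares of $h-1$ and $\nabla^2t$ tend to zero. By the almost splitting theorem \cite{CC}, any pointed limit is a product $\R\times X'$, and a subsequence of these functions converges to the first coordinate. So $X'$ is a limit of level sets, that is, $X'=X$. \qed

\subsection{Proof of Theorem \ref{t:canonical}}
Take a log resolution of $(\oM,F)$ that is an isomorphism outside $F_{\rm sing}$. By inversion of adjunction \cite[Thm 5.50]{KM}, $\Omega$ has no poles along the exceptional divisors. So these have $\beta_i<0$, and $\beta=k=0$. Theorems \ref{t:main}(iii) and \ref{t:linear} apply, and it remains to identify $X$. We use the notation of Theorem \ref{t:analytic}.

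\subsubsection*{Step 1: Bounded potentials}
Put $w=1/z$, and define volume forms $\mu_z$ on the fibres by $\mu=dt\wedge d\theta\wedge\mu_z$. For $t\gg1$, \eqref{e:trace} gives
\[
\omega^{n-1}|_{F_z}=\tfrac1nh\,\mu_z,\qquad \mu_z\sim|dw|_{\omega_0}^{-2}\,\omega_0^{n-1}.
\]
Near $F$, the form $dw$ vanishes only on $F_{\rm sing}$. By the \L ojasiewicz inequality, multiplying $\mu$ by $|dw|_{\omega_0}^{-2\epsilon}$ at worst raises the exceptional $\beta_i$ by $O(\epsilon)$ in the proof of Lemma \ref{l:push}. Thus $\int_{F_z}|dw|_{\omega_0}^{-2\epsilon}\mu_z\leq C$ for small $\epsilon>0$. In other words, $\mu_z/\omega_0^{n-1}$ is bounded in $L^{1+\epsilon}(F_z,\omega_0^{n-1})$, and so is $\omega^{n-1}/\omega_0^{n-1}$.

Ko\l odziej's estimate, in the form \cite[Thm A]{DGG}, bounds the oscillation of a solution of the Monge-Amp\`ere equation in terms of the dimension, the volume, such an $L^{1+\epsilon}$ bound, and the two constants in Skoda's inequality. The latter are uniform by Proposition \ref{p:skoda}(i), as $F$ is reduced and irreducible. Hence $\osc_{F_z}\varphi\leq C$. By \eqref{e:bounds}, $u=\varphi-2Kt$ is bounded on the end, where $\omega=\omega_0+\nu+\ddb u$.

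\subsubsection*{Step 2: Smooth convergence over $F_{\rm reg}$}
For $0<\epsilon<1$, the function $\log\tr_\omega\omega_0-(B+1)u-\epsilon t^2$ tends to $-\infty$ at infinity. We have $\Delta_\omega t^2=h\leq C$, so the maximum principle, used as in \eqref{e:CL}, bounds this function above on the end independently of $\epsilon$. Letting $\epsilon\to0$ and using $h\leq C$ again, we get
\begin{equation}\label{e:lower}
\omega\geq c\,(\omega_0+dt\wedge d\theta).
\end{equation}
Near a point of $F_{\rm reg}$, complete $w$ to coordinates $(w,x')$. By \eqref{e:lower} and $\omega^n=\mu$, the metric $\omega$ is uniformly Euclidean in the coordinates $(\log z,x')$, and so it is bounded with all derivatives. Along any sequence $T_j\to\infty$, its translates in $t$ subconverge smoothly on compact subsets of $Z=\R\times\Sph^1\times F_{\rm reg}$ to
\[
\omega_\infty=\omega_0|_F+\gamma\,dt\wedge d\theta+\ddb u_\infty,\qquad \omega_\infty^n=dt\wedge d\theta\wedge\mu_F,
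\]
with $u_\infty$ bounded. Here $\mu_F=\lim\mu_z$ is the volume form defined by the residue of $\Omega$, and $nV\gamma=\int_F\mu_F$. No volume is lost near $F_{\rm sing}$, by the $L^{1+\epsilon}$ bound in Step 1.

By Step 2 of the proof of Theorem \ref{t:linear}, $h$ is constant in the limit. So on each slice $\{(t,\theta)\}\times F_{\rm reg}$, the form $\omega_\infty^{n-1}$ is a constant multiple of $\mu_F$. Uniqueness of bounded solutions \cite{EGZ} shows that $\omega_\infty$ restricts to $\omega_F=\omega_0|_F+\ddb u_F$ on each slice. Thus $u_\infty-u_F$ depends only on $(t,\theta)$, and the volume equation forces $\omega_\infty=\gamma\,dt\wedge d\theta+\omega_F$.

\subsubsection*{Step 3: The metric completion}
Smooth convergence gives a local isometry of $(Z,\omega_\infty)$ onto an open subset of $\R\times X$. It is injective by \eqref{e:lower}. Its image has full measure, by volume convergence \cite{CC2} and because no volume is lost.

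Choose an $\omega_0$-psh function $\psi$ on $\oM$ with logarithmic poles along $F_{\rm sing}$, smooth elsewhere, such that $\psi\leq u_F$ on $F$. Then $\psi-u_F$ is $\omega_F$-psh. The functions $\zeta_L=\max\{1+(\psi-u_F)/L,0\}$ have compact support in $F_{\rm reg}$ and increase to $1$ as $L\to\infty$. Their Dirichlet energy for $\omega_F$ is $O(1/L)$, by the computation \eqref{e:dirichlet} below.

For $p\in Z$ and $R>0$, let $\phi=\max\{R-d_Z(p,\cdot),0\}$. Then $\zeta_L\phi\to\phi$ in $W^{1,2}$, so $\phi\in W^{1,2}(\R\times X)$ with $|\nabla\phi|\leq1$ almost everywhere. On a Ricci limit space, such a function has a $1$-Lipschitz representative \cite[Thm 6.2]{AGS}. Hence the embedding of $Z$ preserves distances, and $\R\times X$ is the metric completion of $Z$. \qed

\section{Fibrations on ACyl compactifications}\label{s:fibre}

The obstructions to moving $m\oD$ in Theorem \ref{t:fibre} are Ueda classes \cite{Ueda}. We show that they are residues of exact forms, and so vanish by Hodge theory. The idea of using the canonical bundle and Hodge theory to make a divisor move goes back to the work of Miyaoka \cite{Miyaoka} and Kawamata \cite{Kawamata} on abundance in numerical dimension one.

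\begin{proof}[Proof of Theorem \ref{t:fibre}]
A tubular neighbourhood of $\oD$ has the form $U/\langle\iota\rangle$, where $U$ is a K\"ahler manifold containing $D$, with a smooth retraction $p:U\to D$; compare \cite[\S4.2]{HHN}. The meromorphic volume form $\Omega$ lifts to $U$ with a simple pole along $D$ and nowhere vanishing residue $\Omega_D$. We shrink $U$ and refine open covers freely.

\subsubsection*{Step 1: The obstructions vanish}
We claim that for every $l\geq1$ there are local holomorphic defining functions $w_j$ of $D$ such that the $dw_j|_D$ agree with the given trivialisation of the conormal bundle and
\begin{equation}\label{e:ueda}
w_i^{-l}-w_j^{-l}\ \text{ is holomorphic on overlaps.}
\end{equation}
Condition \eqref{e:ueda} is equivalent to $w_i-w_j=O(w_j^{l+1})$, so the claim is clear for $l=1$.

Assume it for $l$. Patching the $w_j^{-l}$ with a partition of unity gives a function $g$ on $U\setminus D$ such that each $g_j=g-w_j^{-l}$ is smooth across $D$. Then $\alpha=\db g$ extends to a smooth $\db$-closed form on $U$, and $\alpha\wedge\Omega=d(g\Omega)$ on $U\setminus D$. Let $\xi$ be a holomorphic $(n-2)$-form on $D$; it is closed because $D$ is compact K\"ahler. The exact form $\alpha\wedge\Omega\wedge p^*\bar\xi$ integrates to zero over the boundary of any tube around $D$. Shrinking the tube gives
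\[
\int_D\alpha\wedge\Omega_D\wedge\bar\xi=0 .
\]
The forms $\Omega_D\wedge\bar\xi$ represent all of $H^{n-1,n-2}(D)$. By Serre duality, $\alpha|_D=\db v$ for some smooth function $v$ on $D$.

Extend the holomorphic functions $g_j|_D-v$ to local holomorphic functions $c_j$ on $U$, and put $\tilde w_j=w_j(1+c_jw_j^l)^{-1/l}$. Then $\tilde w_i^{-l}-\tilde w_j^{-l}=g_j-g_i+c_i-c_j$ vanishes on $D$. This means that $\tilde w_i-\tilde w_j=O(\tilde w_j^{l+2})$, which is the claim for $l+1$.

\subsubsection*{Step 2: A global meromorphic function}
Take the function $g$ for $l=m$, average it over $\langle\iota\rangle$, and cut it off away from $\oD$. Near $D$ the result, still called $g$, is locally the sum of a smooth function and a meromorphic function with leading term $w_j^{-m}$. So $\db g$ extends to a smooth orbifold form $\alpha$ on $\oM$, whose pullback to $D$ is $\db$-exact by Step 1.

By Hodge theory on $\oM$, we have $\alpha=\db v+\bar\xi$ for a smooth function $v$ and a holomorphic $1$-form $\xi$. The pullback of $\bar\xi$ to $D$ is harmonic and $\db$-exact, hence zero. Now $\oM\setminus\oD$ carries a Ricci-flat K\"ahler metric which near $D$ is uniformly equivalent to $|dw_j/w_j|^2$ plus a smooth metric on $U$ \cite[Thm D]{HHN}. For this metric, $|\xi|^2$ is subharmonic and tends to zero at infinity. Therefore $\xi=0$, and $f=g-v$ defines a holomorphic map $\oM\to\P^1$ with $f^*(\infty)=m\oD$.

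On $U$ we have $1/f=w^m$ for a unique holomorphic defining function $w$ with $dw=dw_j$ along $D$, and $\iota^*w=e^{2\pi i/m}w$. The level sets of $w$ near $D$ are diffeomorphic to $D$, and $\iota$ permutes cyclically the $m$ of them that lie over a given large value of $f$. So the fibres of $f$ near infinity are connected. By Stein factorisation, all fibres are connected.
\end{proof}

\appendix

\section{Skoda's inequality on degenerating fibres}\label{app}

We prove Proposition \ref{p:skoda}. For (i) we may assume that $Y_0$ is either reduced and irreducible, or reduced with simple normal crossings. Indeed, semistable reduction \cite{KKMS} achieves the latter by a finite base change and a projective modification over $w=0$. This leaves the smooth fibres unchanged and multiplies $|{\log|w|}|$ by a constant. The new total space is K\"ahler near the central fibre, and it suffices to prove (i) for a K\"ahler form that dominates the pullback of $\omega_0$. Volumes below refer to $\omega_0^{n-1}$.

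\subsubsection*{Step 1: Sublevel sets}
We claim that for each $\delta>0$ there exists $\Lambda$ such that
\begin{equation}\label{e:sublevel}
\Vol\{\psi<-\Lambda\ell\}\leq\delta
\end{equation}
for all small $w\neq 0$ and all $\psi$ as in (i). If not, there are $w_j\to0$, functions $\psi_j$ and numbers $L_j$ with $L_j/\ell(w_j)\to\infty$ and $\Vol\{\psi_j<-L_j\}>\delta$. The function $u_j=\max\{1+\psi_j/L_j,0\}$ takes values in $[0,1]$ and satisfies $\ddb u_j\geq-\omega_0/L_j$. Hence
\begin{equation}\label{e:dirichlet}
\int_{Y_{w_j}}i\partial u_j\wedge\db u_j\wedge\omega_0^{n-2}=-\int_{Y_{w_j}}u_j\,\ddb u_j\wedge\omega_0^{n-2}\leq V/L_j .
\end{equation}
The fibres converge smoothly to $Y_0$ over compact subsets of its regular part. Since $\Vol Y_w=\Vol Y_0$, such subsets account for all but an arbitrarily small part of the volume. By \eqref{e:dirichlet}, a subsequence of the $u_j$ converges in $L^2_{\rm loc}$ to a constant on the regular part of each component of $Y_0$.

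If two components meet, then near a general point of their intersection there are coordinates $(x_1,x_2,x'')$ with $w=x_1x_2$. For fixed $x''$, the fibre is an annulus of modulus $O(\ell)$. By the Cauchy-Schwarz inequality, the squared difference between the means of $u_j$ over fixed collars at the two ends of this annulus is at most $C\ell$ times its Dirichlet energy on the annulus. After integration in $x''$, this is $O(\ell(w_j)/L_j)\to0$ by \eqref{e:dirichlet}. So the two constants agree.

As $Y_0$ is connected, the $u_j$ converge in measure to a single constant. It must be zero, because $u_j$ vanishes on a set of volume $\delta$. Thus $\int u_j\,\omega_0^{n-1}\to0$. But \eqref{e:mean} applied to $L_ju_j$ gives $1\leq C(L_j^{-1}+\int u_j\,\omega_0^{n-1})$. This contradiction proves \eqref{e:sublevel}.

\subsubsection*{Step 2: Finite projections}
Around a point of $Y_0$, choose coordinates $x_1,\dots,x_n$ such that no coordinate axis lies in $Y_0$. Let $\pi$ be a projection that forgets one coordinate. On a suitable polydisc $P=P'\times\Delta$, it exhibits $Y_w\cap P$ as a branched covering of $P'$, of a degree independent of small $w$. Let $\phi\leq0$ be a bounded potential of $\omega_0$ on $P$, and let $v$ be the sum of $\psi+\phi$ over the fibres of $\pi$, counted with multiplicity. Then $v$ is a nonpositive psh function on $P'$, and $\psi\geq v\circ\pi$.

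The mass of $\ddb v$ is at most $C\int_{Y_w}(\omega_0+\ddb\psi)\wedge\omega_0^{n-2}=CV$. If $\delta$ is small, then the projection of the set in \eqref{e:sublevel} misses a point of $\frac12P'$, and $v\geq-C\ell$ at that point. Therefore $v=O(\ell)$ in $L^1$ on compact subsets of $P'$.

By the local $\ddb$-lemma with $L^1$ estimates, on a smaller polydisc we can write $v=v_1+v_2$, where $v_1$ is psh with $\|v_1\|_{L^1}\leq C$ and $v_2$ is pluriharmonic. After shrinking again, $|v_2|\leq C\ell$, and $\int e^{-av_1}\leq C$ for a uniform $a>0$ by \cite[Prop 4.4.5]{Hormander}. Thus
\[
\int e^{-a\psi}\,\pi^*d\mathrm{vol}_{P'}\leq e^{C\ell}
\]
over the part of $Y_w$ in a fixed neighbourhood of the chosen point. The sum of the forms $\pi^*d\mathrm{vol}_{P'}$ over the $n$ coordinate projections is comparable to $\omega_0^{n-1}$. Covering $Y_0$ by finitely many such neighbourhoods proves (i).

\subsubsection*{Step 3: Integration over the base}
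We return to the original manifold $\oM$. Let $\psi$ be as in (ii), and let $w$ be a coordinate centred at any point of $\P^1$. By (i), the coarea formula and \eqref{e:loj}, we have $\int|w|^{C}e^{-a\psi}\omega_0^n\leq C$ over the preimage of a small disc. Small negative powers of $|w|$ are integrable there. So H\"older's inequality gives $\int e^{-\epsilon a\psi}\omega_0^n\leq C$ over the same set, for some $\epsilon>0$. Finitely many such discs cover $\P^1$, which proves (ii). \qed

\end{document}
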